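# The single-copy complexity of quantum spectrum estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that estimating the eigenvalues of a $d$-dimensional quantum state to small constant error, using adaptive measurements on one copy at a time, takes
$$\Theta\!\left(\frac{d^3}{\log^4 d\,\log\log d}\right)$$
copies. The best previous lower bound was $\Omega(d^2/\log^4d)$. Our upper bound disproves the conjecture of Bakshi, Singh and Tan that $d^3/\log^4d$ is optimal. We also determine the complexity within a factor $\log\log d$ at every smaller error, and prove a nearly cubic lower bound for von Neumann entropy estimation.

## 1. Introduction

A *single-copy protocol* measures copies of an unknown state $\rho\in\mathbb C^{d\times d}$ one at a time. Each POVM may depend on all earlier outcomes. Let $n^*(d,\varepsilon)$ be the least number of copies with which such a protocol estimates the sorted spectrum of every $\rho$ to total variation error $\varepsilon$, with probability at least $2/3$. Put
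$$N(d,\varepsilon)=d^3\min\{(\varepsilon\log d)^{-2},(\varepsilon\log d)^{-4}\}.$$

**Previous upper bounds.** Single-copy tomography takes $\Theta(d^3/\varepsilon^2)$ copies [CHLLS]. Pelecanos, Tan, Tang and Wright [PTTW] first showed that the spectrum is cheaper. Bakshi, Singh and Tan [BST] proved $n^*=O(N)$ and conjectured that this is optimal among all adaptive single-copy protocols.

**Previous lower bounds.** Mixedness testing gives $\Omega(d^{3/2}/\varepsilon^2)$ [CHLL]. Fanizza, O'Donnell and Wadhwa [FOW] proved $d^{2-o(1)}$ and listed the single-copy gap as open. The best bound is Wang's $\Omega(N/d)$ [W]. For entropy at constant error, [W] gives $\Omega(d^2/\log^4d)$. The bounds of [FOW, W] also hold for entangled measurements, for which $O(d^2)$ copies suffice at constant error.

**Theorem 1.** There are absolute constants $c,C,\varepsilon_0,d_0>0$ such that the following hold for $d\ge d_0$ and $0<\varepsilon\le\varepsilon_0$.

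* **(a)** $n^*(d,\varepsilon)\ge cN(d,\varepsilon)/\log\log d$.
* **(b)** If $\varepsilon\ge(\log\log d)^{-1/2}$, then $n^*(d,\varepsilon)\le CN(d,\varepsilon)/\log\log d$.
* **(c)** If $\varepsilon\ge d^{-3}$, a single-copy protocol that estimates the von Neumann entropy to additive error $\varepsilon$ needs at least $cd^3/(\varepsilon\log^4d\,\log\log d)$ copies.

For $\varepsilon<(\log\log d)^{-1/2}$, a gap of $\log\log d$ remains between (a) and [BST].

**Method.** Duchi, Jordan and Wainwright [DJW] treat a locally private channel as a contraction. Their bound is uniform over channels, so it survives interaction, and it is strongest for isotropic priors. For multinomials it costs a factor $d$ in sample size.

We apply this idea to measurements. POVM normalization replaces the privacy constraint and gives an operator-valued information budget (§2). We combine the budget with an isotropic Gaussian prior (§3). Where [DJW] bound mutual information, we bound a derivative of order $\log d$. An exact identity shows that this derivative controls all moment-preserving changes of the spectrum (§4).

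The algorithm (§6) uses the fact that compressing a state to a smaller subspace preserves the signal-to-noise ratio of its large eigenvalues. Each adaptive compression damps those eigenvalues slightly, and there is room for about $\log\log d$ compressions.

**Conventions.** Throughout, $d$ is large, $c,C$ are absolute constants, and "polylog" means $(\log d)^C$. Terms $o(1)$ are uniform in the other parameters. We write $\|\cdot\|,\|\cdot\|_1,\|\cdot\|_2$ for the operator, trace and Frobenius norms. The Hermitian matrices form a real Hilbert space $\mathbb H$ with $\langle A,B\rangle=\operatorname{tr}AB$. The operator $H\mapsto\langle a,H\rangle a$ on $\mathbb H$ is denoted $a\otimes a$.

Besides textbook facts, we use the following results.

* **(Q1)** [J] For a continuous $\mathbb H$-valued $L^2$ martingale $(M_t)_{t\le T}$, there is a random $\overline M\succeq0$ with $M_t\preceq\overline M$ for all $t$ and $\mathbb E\|\overline M\|_2^2\le C\,\mathbb E\|M_T\|_2^2$. Junge proves this in discrete time. Weak compactness and path continuity give this form.
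* **(Q2)** [NP] One can turn i.i.d. Bernoulli$(q)$ bits, with unknown $q\le0.3$, into a Bernoulli$(2q)$ bit. The number of bits used has exponential tails, uniformly in $q$.
* **(Q3)** [Z] Consider $m$ i.i.d. centered vectors in $\mathbb R^D$ of norm at most $R$. Their average is within $W_2$ distance $5\sqrt D\,R(1+\log m)/m$ of the Gaussian with the same covariance.
* **(Q4)** [GKKT] For $t\le1$, measuring $Cd/t^2$ single copies gives a Hermitian $\hat\rho$ with $\|\hat\rho-\rho\|\le t$, with probability $1-o(1)$.
* **(Q5)** [Ti] A 1-Lipschitz function on $[0,1]$ has a polynomial approximation of degree $r$ whose error at $u$ is at most $C(\sqrt u/r+1/r^2)$.

## 2. Measurements as a contraction

A *Gaussian protocol* for $X\in\mathbb H$ observes
$$dy_s=\langle a_s,X\rangle\,ds+dW_s,\qquad 0\le s\le T.$$
Here $W$ is Brownian motion, and $a_s\in\mathbb H$ is bounded and predictable from the past of $y$ and private randomness. The protocol is *$\sigma$-flat* if $\int_0^Ta_s^2\,ds\preceq\sigma^2I$ on every path. By Girsanov's theorem, the likelihood at time $t$ relative to $X=0$ is
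$$\exp\big(\langle h_t,X\rangle-\tfrac12\langle X,A_tX\rangle\big),\qquad h_t=\int_0^ta_s\,dy_s,\quad A_t=\int_0^ta_s\otimes a_s\,ds.\tag{1}$$

**Lemma 2.** Let $0<\beta\le1$ and $\beta n\ge d^{5/2}$. Every single-copy protocol on $n$ copies can be simulated by a $\sigma$-flat Gaussian protocol with $\sigma^2=Cn/(\beta d)$, in the following sense. Whenever $X\succeq\beta I/2$ and $d/2\le\operatorname{tr}X\le2d$, the simulated output is within total variation $o(1)$ of the true output on $X/\operatorname{tr}X$.

*Proof.* We may refine each POVM to have elements $d\,vv^*\nu(dv)$, where $\nu$ is a probability measure on unit vectors and
$$\int vv^*\,\nu(dv)=I/d.\tag{2}$$
We must sample $v$ with $\nu$-density proportional to $v^*Xv$. While $a_s=vv^*/\beta$, we observe a Brownian motion with drift $x=v^*Xv/\beta\in[1/2,\,2d/\beta]$.

*A coin.* Run the motion until it has moved by $\pm1$. It moves down with probability $q=1/(1+e^{2x})<0.3$, and the duration has $L^2$ norm at most $C/x$. Draw $k\ge1$ with probability $2^{-k}$ and multiply $k$ bits produced by (Q2). The resulting bit has mean $\sum_{k\ge1}q^k=e^{-2x}$. The total duration still has $L^2$ norm at most $C/x$.

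*A trial.* Fix $\eta>0$ with $n\eta d/\beta=o(1)$. Draw $v\sim\nu$ and run the motion from $\eta$ until it leaves $(0,1)$. It reaches $1$ with probability
$$\pi_x=\frac{1-e^{-2\eta x}}{1-e^{-2x}}\le4\eta x.$$
By optional stopping, the mean duration is $(\pi_x-\eta)/x\le4\eta$. From any starting point the mean duration is at most $2$, so the Markov property bounds the second moment by $16\eta$.

If the motion reaches $1$, toss the coin, and accept $v$ if the bit is $0$. Given $v$, the acceptance probability is $1-e^{-2\eta x}$. The first two moments of the whole trial's duration are at most $C\eta$, uniformly in $v$.

*A copy.* Repeat trials until one accepts. The accepted $v$ has the required law up to total variation $O(\eta d/\beta)$. The number of trials is geometric with mean at most $2\beta/\eta$.

For copy $i$, let $B_i$ be the sum over its trials of $(\text{duration})\cdot vv^*$. Let $\mathbb E_i$ denote expectation given the earlier copies. Wald's identities and (2) give
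$$\mathbb E_iB_i\preceq C\beta I/d,\qquad \mathbb E_i\|B_i\|_2^2\le\mathbb E_i(\operatorname{tr}B_i)^2\le C\beta.$$
By Chebyshev's inequality, $\|\sum_i(B_i-\mathbb E_iB_i)\|_2\le\beta n/d$ except with probability $Cd^2/(\beta n)=o(1)$. On this event
$$\int a_s^2\,ds=\beta^{-2}\sum_iB_i\preceq \frac{Cn}{\beta d}I.$$
Abort if this budget is about to be exceeded. This makes the protocol flat on every path and bounds its duration. ∎

## 3. A matrix martingale inequality

For $B\succeq0$, the linear map $a\otimes a\mapsto aBa$ sends positive operators on $\mathbb H$ to positive matrices. It sends $\mathrm{Id}$ to $(\operatorname{tr}B)I$. Hence
$$\int b\otimes b\preceq\int a\otimes a\ \Rightarrow\ \int b^2\preceq\int a^2,\qquad \int b\otimes b\preceq\kappa\,\mathrm{Id}\ \Rightarrow\ \int bBb\preceq\kappa(\operatorname{tr}B)I.\tag{3}$$

The matrix Freedman inequality [Tr] loses a factor $\sqrt{\log d}$. For Gaussian matrices with small covariance, Bandeira, Boedihardjo and van Handel [BBvH] remove this loss. We need an adaptive counterpart.

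**Lemma 3.** Let $m_t=\int_0^tb_s\,dW_s$, with $b_s\in\mathbb H$ bounded and predictable. Let $K\ge\log d$, and suppose that almost surely
$$\int_0^Tb_s^2\,ds\preceq\sigma^2I,\qquad\int_0^Tb_s\otimes b_s\,ds\preceq\frac{K\sigma^2}{d}\,\mathrm{Id}.$$
Then $\|m_T\|\le C\sigma\sqrt{\log K}$ with probability $1-o(1)$.

*Proof.* Take $\sigma=1$. Since $-m$ satisfies the same hypotheses, it suffices to bound the top eigenvalue. Put
$$\theta=3\sqrt{\log K},\quad p=2\log d,\quad\varphi(y)=\min\{1,e^{\theta(y-\theta)}\},\quad R(y)=2\theta+p\varphi(y).$$
Define $Y$ by $Y_0=0$ and $dY=b\,dW-bR(Y)b\,ds$. The drift is Lipschitz, so $Y$ is well defined. Work in an eigenbasis of $Y$, with eigenvalues $y_i$. By Itô's formula, for smooth $f$ the drift of $\operatorname{tr}f(Y)$ is
$$\frac12\sum_{i,j}|b_{ij}|^2\Big(f'[y_i,y_j]-f'(y_i)R(y_j)-f'(y_j)R(y_i)\Big),\tag{4}$$
where $f'[x,y]$ is the divided difference of $f'$.

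*Step 1: bounding $Y_T$.* Choose a smooth $g>0$ with $g(0)=1$ such that $(\log g)'$ is nondecreasing, equals $\theta$ on $(-\infty,\theta+1]$, and equals $\theta+p$ on $[\theta+2,\infty)$. For $x\ge y$ we have $g[x,y]\le g(x)R(y)$, by three cases:

* If $y\ge\theta$, then $g[x,y]\le(\theta+p)g(x)$ and $\varphi(y)=1$.
* If $x\le\theta+1$, then $g[x,y]\le\theta g(x)$.
* Otherwise $x-y\ge1$, so $g[x,y]\le g(x)$.

Take $f(x)=\int_{-\infty}^xg$. By (4), $\operatorname{tr}f(Y)$ is a nonnegative supermartingale starting at $d/\theta$. Since $f(\theta+4)\ge e^p=d^2$, we get $Y_T\preceq(\theta+4)I$ with probability at least $1-1/d$.

*Step 2: one matrix that dominates $e^{\theta Y_t}$ at all times.* For $f(y)=e^{2\theta y}$ we have $f'[x,y]\le\theta(f'(x)+f'(y))$. So (4) is at most $-2\theta^2\operatorname{tr}(e^{2\theta Y}b^2)$. It follows that
$$q_s:=\operatorname{tr}\big((I+2e^{2\theta Y_s})b_s^2\big)\quad\text{satisfies}\quad\mathbb E\int_0^Tq_s\,ds\le3d.$$
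For $\alpha,\alpha'\ge0$ with $\alpha+\alpha'\le1$, comparing entries gives
$$\|e^{\alpha\theta Y}be^{\alpha'\theta Y}\|_2^2\le q.\tag{5}$$
The formulas of Itô and Duhamel give
$$de^{\theta Y}=\theta\int_0^1e^{\alpha\theta Y}\,dY\,e^{(1-\alpha)\theta Y}d\alpha+\theta^2\Big(\int_{\alpha_0+\alpha_1+\alpha_2=1}e^{\alpha_0\theta Y}be^{\alpha_1\theta Y}be^{\alpha_2\theta Y}\Big)ds.$$
Write this as $e^{\theta Y_t}=I+M_t+\int_0^tD_s\,ds$, with $M$ a martingale. By (5) and Cauchy–Schwarz,
$$\mathbb E\|M_T\|_2^2\le3\theta^2d,\qquad \|D_s\|_1\le\theta(3\theta+p)q_s.$$
Take $\overline M$ from (Q1) and put $B=I+\overline M+\int_0^T|D_s|\,ds$. Then $e^{\theta Y_t}\preceq B$ for all $t$, and $\mathbb E\operatorname{tr}B\le C\theta(\theta+p)d$.

*Step 3: bounding the compensator.* We have $\varphi(Y_s)\preceq e^{-\theta^2}B$. The matrix $B$ is not adapted, but (3) holds pathwise. Therefore
$$m_T=Y_T+\int_0^TbR(Y)b\,ds\preceq Y_T+\big(2\theta+pK^{-8}\operatorname{tr}B/d\big)I.$$
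The term $pK^{-8}\operatorname{tr}B/d$ has expectation $O(1/K)$. Markov's inequality finishes the proof. ∎

## 4. Moment matching against adaptive protocols

Moment matching is a standard route to lower bounds for functionals [WY]. The next theorem is a single-copy analogue of Wang's theorem for entangled measurements [W].

**Theorem 4.** Let $r=\lceil5\log d\rceil$, $0<\beta\le1/4$, $0<w\le\beta\log^3d$, and $\delta=w/\log^4d$. Let $\mu_0,\mu_1$ be probability measures on $[0,w]$ with mean at most $1$ and equal moments of all orders below $r$. Then there are matrices $X_0,X_1\succeq\beta I$ of trace $d$, and random states $\rho_0,\rho_1$, with these properties.

1. For every locally Lipschitz $f$ on $(0,\infty)$,
$$\Big|\tfrac1d\operatorname{tr}\big(f(X_0)-f(X_1)\big)-\tfrac14\int f(\beta+x)\,d(\mu_0-\mu_1)\Big|\le d^{-1/4}\int_\beta^{\beta+w}|f'|.$$
2. For $t=0,1$, the state $\rho_t$ is within $2\delta$ in trace norm of a unitary conjugate of $X_t/d$.
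3. A single-copy protocol with $n\le c\beta d^3/(w^2\log\log d)$ copies accepts $\rho_0$ and $\rho_1$ with probabilities that differ by $o(1)$.

*Proof.* Put $q=r-1$.

**Step 1: a path of spectra.** We construct a Lipschitz path $X_t=\beta I+\operatorname{diag}x(t)$, $0\le t\le1$, such that:

* at least $d/2$ coordinates of $x$ are identically zero;
* every nonconstant coordinate stays in $[0,w]$;
* $\sum_jx_j^k$ is constant for each $k<r$;
* $\int_0^1\sum_j|\dot x_j|\,dt\le d^2w$.

Parametrize $[0,w]$ by $x=w\sin^2(\phi/2)$ and let $\mathbf c(x)=(\cos k\phi)_{k=1}^q$. The $k$th entry is a polynomial of degree $k$ in $x$.

For $t=0,1$, draw $\lfloor d/4\rfloor$ independent points $y_i^t\sim\mu_t$. By the Hoeffding and Dvoretzky–Kiefer–Wolfowitz inequalities, we can fix an outcome with two properties. All partial sums of $\mathbf c(y_i^1)-\mathbf c(y_i^0)$ have Euclidean norm at most $d^{0.6}$. Each empirical distribution function is within $d^{-0.4}$ of that of $\mu_t$. Now move $y_i^0$ to $y_i^1$, one index at a time, linearly in the angle.

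To keep the moments exactly constant, add $q$ groups of $\lceil d^{0.7}\rceil$ equal coordinates, starting at angles $\phi_l=\pi l/r$. At this point the map $(\phi_l)_l\mapsto(\sum_l\cos k\phi_l)_k$ has Jacobian $(-k\sin(\pi kl/r))_{k,l}$. Its least singular value is at least $1$, by orthogonality of the discrete sine transform. The Jacobian is $q^3$-Lipschitz, so the map has a 2-Lipschitz inverse on a ball of radius $1/(4q^3)$.

The required correction is $O(d^{-0.1})$, so these groups can cancel the change in $\sum_i\mathbf c(y_i)$ at all times. The total length of the path is $O(dq^2w)\le d^2w$.

Set the other coordinates to zero. The trace is then constant and at most $d/2+o(d)$. Raise one zero coordinate to a constant that makes the trace $d$. The difference of the two endpoint distribution functions of $x$ is within $d^{-1/4}$ of that of $\frac14(\mu_0-\mu_1)$, and vanishes outside $[0,w]$. Integration by parts gives property 1.

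Let $U$ be a Haar unitary. Let $G\sim\mathcal N(0,\kappa^{-1}\mathrm{Id})$ on $\mathbb H$, with $\kappa=9d/\delta^2$. Then $\|G\|\le\delta\le\beta/2$ with probability $1-o(1)$. Conditioned on this event, let $\rho_t$ be $UX_tU^*+G$ divided by its trace. Property 2 follows.

**Step 2: an acceptance function with a small $r$th derivative.** Pad the protocol so that $n$ is the integer part of the bound in property 3, and apply Lemma 2. Then $\sigma^2\asymp c\,d^2/(w^2\log\log d)$, so $d\kappa/\sigma^2\le\log^9d$.

For any $X\in\mathbb H$, run the Gaussian protocol on $X+G$, with $G$ unconditioned. Put
$$\Gamma_s=\kappa(\kappa+A_s)^{-1},\qquad Q=\Gamma_TA_T=\kappa(\mathrm{Id}-\Gamma_T),\qquad m_s=\Gamma_s(h_s-A_sX).$$
Integrating (1) over $G$ shows that the likelihood of $X$ is proportional to
$$\exp\big(\langle\Gamma_Th_T,X\rangle-\tfrac12\langle X,QX\rangle\big).$$
It also shows that the posterior mean of $G$ at time $s$ is $m_s/\kappa$.

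Let $b_s=\Gamma_sa_s$. Then $d\Gamma_s=-\kappa^{-1}b_s\otimes b_s\,ds$, which gives the Kalman–Bucy equations
$$dm_s=b_s\big(dy_s-\langle a_s,X+m_s/\kappa\rangle ds\big),\qquad\int_0^Tb_s\otimes b_s\,ds=Q.$$
The expression in parentheses is the innovation process, which is a Brownian motion. Since $Q\preceq A_T$ and $Q\preceq\kappa\,\mathrm{Id}$, (3) and Lemma 3 apply. With probability $1-o(1)$,
$$\|m_T\|\le\Lambda:=C\sigma\sqrt{\log\log d}.$$
Choose $c$ so that $\Lambda\le d/(250w)$.

We need an $r$th moment bound, which we obtain from a ghost sample. After the run, reveal $z=QX+g$, where $g\sim\mathcal N(0,Q)$ given the transcript. This multiplies the likelihood by $\exp(\langle z,X\rangle-\frac12\langle X,QX\rangle)$. The statistic $\Gamma_Th_T-z=m_T-g$ can be computed without knowing $X$. Define
$$\chi=\mathbf 1\{\text{the protocol accepts and }\|\Gamma_Th_T-z\|\le2\Lambda\},\qquad F(X)=\mathbb E_X\chi.$$

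Given $Q$, Lemma 3 with a deterministic integrand shows that $\|g\|\le\Lambda$ with probability $1-o(1)$. Thus $F$ differs from the acceptance probability by $o(1)$. Gaussian concentration also gives $(\mathbb E\|g\|^r)^{1/r}\le\Lambda+C\sqrt{\kappa r}\le2\Lambda$.

Let $g'\sim\mathcal N(0,2Q)$ be conditionally independent of $g$, and put $Z=m_T+g+\mathrm ig'$. The likelihood formula gives
$$F(X+H)=\mathbb E_X\big[\chi\,e^{\langle m_T+g,H\rangle-\langle H,QH\rangle}\big]=\mathbb E_X\big[\chi\,e^{\operatorname{tr}ZH}\big].$$
So $F$ extends to an entire function on $\mathbb C^{d\times d}$. When $\chi=1$, we have $\|Z\|\le2\Lambda+2\|g\|+\|g'\|$. Hence, at every Hermitian $X$,
$$D^rF(X)[H_1,\dots,H_r]=\mathbb E\Big[\chi\prod_{i=1}^r\operatorname{tr}ZH_i\Big],\qquad\mathbb E\,\chi\|Z\|^r\le\Big(\frac d{25w}\Big)^r.\tag{6}$$
The average $\bar F(X)=\mathbb E_UF(UXU^*)$ also satisfies (6), with $U^*ZU$ in place of $Z$. It remains to show that $\bar F(X_1)-\bar F(X_0)=o(1)$.

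**Step 3: the cycle identity.** Fix a moving coordinate $j$ and distinct identically zero coordinates $i_1,\dots,i_q$. With $E_{ab}$ the matrix units, put
$$\gamma_j=D^r\bar F(X_t)[E_{ji_1},E_{i_1i_2},\dots,E_{i_qj}].$$
We claim that $\gamma_j$ does not depend on the choice of $i_1,\dots,i_q$, and that
$$\frac d{dt}\bar F(X_t)=\sum_jx_j^{r-1}\dot x_j\,\gamma_j.\tag{7}$$

Both claims are linear in $\bar F$. By Taylor expansion, it suffices to prove them for a conjugation-invariant polynomial. Such a polynomial has the form $\Phi(p_1,\dots,p_d)$, where $p_k(X)=\operatorname{tr}(X-\beta I)^k$.

The $r$ matrix units form a directed cycle. Expand $p_k$ as a sum over closed walks. No closed walk uses a nonempty proper subset of the cycle's edges, so the corresponding mixed derivatives vanish. A walk that uses each edge once has nonzero weight only if its other $k-r$ steps are loops at $j$. So the full mixed derivative of $p_k$ is $kx_j^{k-r}$ for $k\ge r$, and $0$ for $k<r$. The chain rule gives
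$$\gamma_j=\sum_{k\ge r}kx_j^{k-r}\,\partial_k\Phi.$$
Since $p_1,\dots,p_{r-1}$ are constant on the path, (7) follows.

Choose $q$ disjoint blocks of identically zero coordinates, each of size $\ell=\lfloor d/2q\rfloor$. Let $P_1,\dots,P_q$ be their projectors. Sum (6) over the $q!\,\ell^q\ge(d/9)^q$ tuples $(i_1,\dots,i_q)$ that use each block once. The products of entries of $Z$ add up to the coefficient of $\omega_1\cdots\omega_q$ in
$$\big(Z(\Omega Z)^q\big)_{jj},\qquad\Omega=\sum_l\omega_lP_l.$$
Integrating over $|\omega_l|=1$ bounds this coefficient by $\|Z\|^r$. Thus $|\gamma_j|\le(9/d)^q(d/25w)^r$. Finally, (7) gives
$$|\bar F(X_1)-\bar F(X_0)|\le d^2w^r(9/d)^q(d/25w)^r\le d^3e^{-r}\le d^{-2}.\qquad∎$$

## 5. Proof of Theorem 1(a) and (c)

For $1\le k\le r$, consider the Fejér–Korovkin kernel
$$\mathcal K(\phi)=\frac2{k+1}\Big|\sum_{l=1}^k\sin\frac{\pi l}{k+1}\,e^{\mathrm il\phi}\Big|^2.$$
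It has degree $k-1$, mean $1$, and nonnegative Fourier coefficients. Also $\hat{\mathcal K}(1)=\cos\frac\pi{k+1}$, $\mathcal K\le k$, and $\mathcal K(0)\ge ck$.

Let $\phi_j=\pi j/2r$ for $j\in\mathbb Z_{4r}$. Let $\mu_t$ put mass $\mathcal K(\phi_j)/2r$ at $w\sin^2(\phi_j/2)$ for each $j\equiv t\pmod2$. Both grids integrate trigonometric polynomials of degree below $2r$ exactly. So $\mu_0,\mu_1$ are probability measures with equal moments below order $r$. Their mean is
$$w\sin^2\frac\pi{2k+2}\le\frac{2.5\,w}{(k+1)^2}.$$

**Part (a).** Take $\beta=1/4$, $w\le r^2/4$ and $k=\lceil2\sqrt w\rceil$. Let $f(\beta+x)$ be the distance from $x$ to the even nodes. This function is 1-Lipschitz, and at an odd node it is at least $cw|\sin\phi_j|/r$.

Since $\mathcal K\le k$, the odd angles within $1/(3k)$ of $\{0,\pi\}$ carry mass at most $1/2$. Hence
$$\int f(\beta+x)\,d(\mu_1-\mu_0)\ge\frac{cw}{rk}\ge\frac{c'\min\{w,\sqrt w\}}r.$$
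Choose $w=\max\{C\varepsilon r,(C\varepsilon r)^2\}$, which is at most $r^2/4$ if $\varepsilon_0$ is small. Then $\delta=o(\varepsilon)$. By properties 1 and 2, every possible spectrum of $\rho_0$ is more than $2\varepsilon$ from every possible spectrum of $\rho_1$. An estimator therefore distinguishes them with advantage $1/3$. Property 3 gives $n\ge cd^3/(w^2\log\log d)$, which is (a). ∎

**Part (c).** Take $\beta=C\varepsilon$, $w=\beta r^2$ and $k=r$. For $u>0$, the function $g_u(\phi)=1/(u+w\sin^2(\phi/2))$ has Fourier coefficients
$$\hat g_u(l)=\frac{e^{-2|l|\operatorname{arsinh}\sqrt{u/w}}}{\sqrt{u(u+w)}}>0.$$
Therefore
$$\Delta(u):=\int\frac{d(\mu_0-\mu_1)}{u+x}=2\sum_{l\text{ odd}}\widehat{\mathcal Kg_u}(2rl)\ge\mathcal K(0)\,\hat g_u(3r).$$
This is positive for all $u$, and at least $c/\beta$ for $u\in[\beta,2\beta]$.

Let $f(x)=x\log x$, so that $f''(x)=\int_0^\infty2s(x+s)^{-3}ds$. Since $\mu_0-\mu_1$ annihilates affine functions,
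$$\int f(\beta+x)\,d(\mu_0-\mu_1)=\int_0^\infty s\,\Delta(\beta+s)\,ds\ge c\beta.$$
The entropy of $X_t/d$ is $\log d-\operatorname{tr}f(X_t)/d$. By property 1, the two entropies differ by more than $3\varepsilon$ when $C$ is large. By Fannes' inequality, passing to $\rho_t$ changes each by $O(\delta\log(d/\delta))=o(\varepsilon)$. Property 3 gives (c). ∎

## 6. The algorithm: proof of Theorem 1(b)

Notation in this section is independent of §§2–5. Put
$$L=\lfloor\log\log d\rfloor,\qquad w=\varepsilon^2\log^2d,\qquad\tau=Lw/d,\qquad m=\lceil400d/\tau^2\rceil.$$
Assume $\varepsilon^2L\ge c$. We achieve error $O(\varepsilon)$ with probability $1-o(1)$, using $O(Lm)=O(d^3/(Lw^2))$ copies. Rescaling $\varepsilon$ then proves (b).

A $k\times k'$ matrix is *standard* if its entries are i.i.d. complex Gaussians of variance $1/k$. To *clip* a matrix at $t$ is to lower to $t$ all its singular values above $t$. Clipping is the projection onto a convex set, so it is nonexpansive in $\|\cdot\|_2$.

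### 6.1 Removing the largest eigenvalues

This step is the bucketing of [PTTW]. By (Q4), $O(Lm)$ copies give $\|\hat\rho-\rho\|\le\varepsilon\tau$. Let $\Pi$ project onto the eigenvalues of $\hat\rho$ above $\tau$. Put $\bar\Pi=I-\Pi$ and $\rho'=\bar\Pi\rho\bar\Pi$. Then
$$\operatorname{rank}\Pi\le2/\tau,\qquad\|\rho'\|\le2\tau,\qquad\|\rho-\Pi\hat\rho\Pi-\rho'\|_1\le6\varepsilon.$$
By Mirsky's inequality, it suffices to estimate the spectrum of $\rho'$ to $\ell_1$ error $O(\varepsilon)$.

Put $Y_0=\rho'/(20\tau)$, so that $\|Y_0\|\le1/10$. For $V\in\mathbb C^{d\times k}$, define $Y(V)=\frac dkV^*Y_0V$.

### 6.2 Measuring a compression

The next lemma shows that the noise level does not depend on $k$.

**Lemma 5.** Let $d/\log^2d\le k\le d$, $\|V\|\le3$ and $\operatorname{tr}Y(V)\le1/\tau$. From $m$ copies we can produce a matrix whose law is within Frobenius $W_2$ distance polylog of $Y(V)+Z/20$, where $Z$ is a standard $k\times k$ matrix.

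*Proof.* Put $S=V^*\rho'V/9$, $p=\operatorname{tr}S$ and $\gamma=9d/(20\tau k)$, so that $Y(V)=\gamma S$. Use the POVM with elements $\frac k9\bar\Pi Vuu^*V^*\bar\Pi\,du$, for uniform unit $u\in\mathbb C^k$, together with one failure outcome. Record $\xi=(k+1)uu^*-I$, or $\xi=0$ on failure.

The moments of $u$ give $\mathbb E\xi=S$ and, for traceless Hermitian $H$,
$$\mathbb E\langle\xi,H\rangle^2=\frac{k+1}{k+2}\big(p\operatorname{tr}H^2+2\operatorname{tr}SH^2\big).$$
Since $\|S\|\le2\tau$, the covariance on traceless matrices is within $C(\tau+1/k)$ of $p\,\mathrm{Id}$. In the remaining direction the variance is at most $1$. Also $\|\xi\|_2\le Ck$.

Let $\bar\xi$ be the average of the $m$ records. By (Q3), the $W_2$ distance from $\gamma\bar\xi-Y(V)$ to $\mathcal N(0,\gamma^2p\,\mathrm{Id}/m)$ is at most
$$C\gamma\Big(\frac{k^2\log m}m+k\sqrt{\frac{\tau+1/k}m}\Big)\le\text{polylog}.$$
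Moreover, $\gamma^2p/m\le\gamma/(\tau m)\le1/(800k)$. Add independent Hermitian Gaussian noise to raise this variance to $1/(800k)$. Then add $\mathrm i$ times another Hermitian Gaussian of that variance. The total Gaussian noise has the law of $Z/20$. Using the observed success frequency in place of $p$ costs a further $O(\gamma km^{-3/4})=o(1)$ in $W_2$. ∎

### 6.3 The rounds

Let $k_j=\lceil d/4^j\rceil$ and $V_0=I$. In round $j=0,\dots,L$, apply Lemma 5 to $V_j$ to obtain $\hat Y_j$. If $j<L$, draw standard $k_j\times k_{j+1}$ matrices $G,G'$. Abort in the exponentially unlikely event $\|G\|>2$. Put
$$J=\frac1{\sqrt2}\Big((I-\hat Y_j)G+G'\big(I-G^*G/400\big)^{1/2}\Big),$$
and let $V_{j+1}$ be $V_jJ$ clipped at $3$.

**The ideal process.** First suppose that $\hat Y_j=Y_j+Z/20$ exactly, where $Y_j=Y(V_j)$, and omit the clipping. Given $G$, the matrix $-ZG/20+G'(I-G^*G/400)^{1/2}$ is standard. So, up to the abort probability, $J$ has the law of $(I-Y_j+Y_j^2/2)^{1/2}\tilde G$ with $\tilde G$ standard. Therefore
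$$Y_{j+1}=\frac{k_j}{k_{j+1}}\tilde G^*h(Y_j)\tilde G,\qquad h(y)=y-y^2+y^3/2.\tag{8}$$

For fixed $A$ and a standard $k\times k'$ matrix $\tilde G$ of these sizes, with probability at least $1-d^{-10}$,
$$\|A\tilde G\|\le\frac{\sqrt2\|A\|_2+(\sqrt{k'}+\log d)\|A\|}{\sqrt k},\qquad\|A\tilde G\|_2^2\le(1+d^{-1/3})\frac{k'}k\|A\|_2^2.$$
The first bound is the Chevet–Gordon inequality, applied to real and imaginary parts, together with Gaussian concentration. The second is Gaussian concentration.

Apply these bounds with $A=V_j(I-Y_j+Y_j^2/2)^{1/2}$ and with $A=h(Y_j)^{1/2}$. Note that $\tau k_j\ge Lw/4^L\ge\sqrt{\log d}$. Inductively,
$$\|V_j\|_2^2\le(1+o(1))k_j,\qquad\|V_{j+1}\|\le\sqrt2+\tfrac12\|V_j\|+o(1),$$
$$\operatorname{tr}Y_j\le\frac1{10\tau},\qquad\|Y_{j+1}\|^{1/2}\le\|Y_j\|^{1/2}+C(\log d)^{-1/4}.$$
Thus, with probability $1-o(1)$, for all $j\le L$,
$$\|V_j\|\le3,\qquad\|Y_j\|\le1/5,\qquad\operatorname{tr}Y_j/k_j\le(\log d)^{-1/2}.\tag{9}$$

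**The actual process.** Couple it to the ideal process round by round, using Lemma 5 and the same $G,G'$. Let $e_j$ be the Frobenius distance between the two versions of $V_j$.

By Markov's inequality, the two versions of $\hat Y_j$ differ by at most $\text{polylog}\cdot(1+e_j)$, except with probability $1/\log d$. Clipping fixes the ideal $V_{j+1}$, so $e_{j+1}\le\text{polylog}\cdot(1+e_j)$. All these errors are therefore at most $(\log d)^{CL}=d^{o(1)}$. The traces of the two versions of $Y(V_j)$ differ by at most $d^{1/2+o(1)}\ll1/\tau$, so the hypotheses of Lemma 5 continue to hold.

From now on, $Y_j$ denotes the ideal matrices.

### 6.4 Recovering a transform of $Y_0$

Let $\psi_A(z)=\operatorname{tr}[zA(I+zA)^{-1}]$. We need three facts. The first two hold with probability $1-o(1)$, simultaneously for all $j$ and $z$. We prove concentration at each fixed $z$; a net of polynomial size gives uniformity.

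**Fact A.** For complex $|z|\le1$, the data determine $\psi_{Y_j}(z)$ to within $d^{1/2+o(1)}$.

*Proof.* On the ball $\|A\|\le1/2$, the map $A\mapsto\psi_A(z)$ is holomorphic and $4\sqrt d$-Lipschitz in $\|\cdot\|_2$. Let $Z'$ be $Z$ clipped at $3$, which equals $Z$ with overwhelming probability. The law of $Z'$ is invariant under multiplication by phases. By the mean value property,
$$\mathbb E\,\psi_{Y_j+Z'/20}(z)=\psi_{Y_j}(z).$$
Gaussian concentration bounds the fluctuation by polylog. So it suffices to evaluate $\psi$ at the actual $\hat Y_j$ clipped at $1/2$. ∎

**Fact B.** For $0\le z\le L$,
$$\big|\psi_{Y_{j+1}}(z)-\psi_{h(Y_j)}(\zeta_j(z))\big|\le\text{polylog},\qquad\zeta_j(z)=z\big(1-\psi_{Y_{j+1}}(z)/k_{j+1}\big).$$

This is the Marchenko–Pastur equation. Inverting it to estimate a spectrum follows El Karoui [EK].

*Proof.* Put $H=h(Y_j)$. By (8), $Y_{j+1}$ has the same nonzero eigenvalues as the sample covariance $\Sigma$ of $k_{j+1}$ complex Gaussian vectors with covariance $H$. The quantity $\psi_\Sigma(z)$ is an $O(\sqrt z)$-Lipschitz function of the underlying unit-variance Gaussians. So it fluctuates by at most polylog, and $\zeta=\zeta_j(z)\ge0$ fluctuates by at most $\text{polylog}/d$.

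Let $R=(I+z\Sigma)^{-1}$. Gaussian integration by parts gives $\mathbb E[z\Sigma R]=\mathbb E[\zeta HR]$, that is, $\mathbb E[(I+\zeta H)R]=I$. Replacing $\zeta$ by its mean $\bar\zeta$ yields
$$\|\mathbb ER-(I+\bar\zeta H)^{-1}\|\le\text{polylog}/d.$$
Take traces, and use that $\psi_H$ is $d$-Lipschitz on $[0,\infty)$. ∎

**Fact C.** Let $\omega\ge1$ and $\zeta=\omega^3/(\omega^2+\omega+\frac12)$. Then $\zeta\le\omega-0.6$. There are explicit numbers $c_1\ge1/3$, $|c_2|\le C$ and $|\omega_2|\le1$ such that, for $0\preceq Y\preceq I/5$,
$$\psi_{h(Y)}(\zeta)=c_1\psi_Y(\omega)+2\operatorname{Re}\big(c_2\psi_Y(\omega_2)\big).$$

*Proof.* First, $\omega-\zeta=(\omega^2+\omega/2)/(\omega^2+\omega+\frac12)\ge0.6$.

Factor $1+\zeta h(y)=\prod_{i=1}^3(1+\omega_iy)$. The $\omega_i$ solve $t^3/(t^2+t+\frac12)=\zeta$. The left side has positive derivative at every real $t\ne0$. So $\omega_1=\omega$, and $\omega_3=\bar\omega_2$ is not real. The product of the roots gives $|\omega_2|^2=\zeta/(2\omega)\le1/2$.

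Apply $\zeta\partial_\zeta$ to the logarithm of the factorization and sum over the eigenvalues of $Y$. This gives $\psi_{h(Y)}(\zeta)=\sum_ic_i\psi_Y(\omega_i)$, where
$$c_i=\frac{\omega_i^2+\omega_i+1/2}{\omega_i^2+2\omega_i+3/2}.$$
Clearly $c_1\ge1/3$. The zeros of the denominator have modulus $\sqrt{3/2}$, so $|c_2|\le C$. ∎

**Backward induction.** Put $z_j=1+(L-j)/2$. We estimate $\psi_{Y_j}$ on $[0,z_j]$ for $j=L,\dots,0$. Fact A covers $[0,1]$, and hence the case $j=L$.

Suppose we know $\psi_{Y_{j+1}}$ on $[0,z_{j+1}]$ to within $\eta$. Given $\omega\in[1,z_j]$, the number $\zeta$ of Fact C is at most $z_{j+1}-0.1$. By (9), $\zeta_j(z)=z-o(1)$ on $[0,L]$. So $\zeta_j(z)=\zeta$ has a solution in $[0,z_{j+1}]$.

Our estimate lets us find a $z$ in this interval with $|\zeta_j(z)-\zeta|\le2L\eta/k_{j+1}$. Fact B then gives $\psi_{h(Y_j)}(\zeta)$ to within $\text{polylog}\cdot(1+\eta)$. Facts A and C give $\psi_{Y_j}(\omega)$.

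Each step multiplies the error by at most polylog and adds $d^{1/2+o(1)}$. After $L$ steps, we know $\psi_{Y_0}$ on $[0,L/2]$ to within $d^{2/3}$.

### 6.5 Recovering the spectrum

We finish with polynomial approximation that is sharper near zero, as in [BST]. Let $x$ be the sorted spectrum of $d\rho'$. It satisfies $0\le x_i\le2Lw$ and $\sum_ix_i\le d$. Choose any sorted $x'$ that satisfies these constraints and whose transform fits our estimate to within $d^{2/3}$. Output $x'/d$.

Put $w'=40w$, $u=x/(x+w')$ and $\nu=\frac1d\sum_i(\delta_{u_i}-\delta_{u_i'})$. At $z=(1-s)L/2$,
$$\psi_{Y_0}(z)=\sum_i\frac{(1-s)u_i}{1-su_i}.$$
So the function $\Phi(s)=\int\frac u{1-su}\,d\nu$ is $O(d^{-1/3})$ on $[0,1/2]$. It is holomorphic and $O(1)$ on $|s|\le3/4$. By the two-constants theorem, it is $O(d^{-c})$ on $|s|\le1/2$. Cauchy's estimate gives $|\int u^k\,d\nu|\le C2^kd^{-c}$.

The coefficients of a polynomial $P$ of degree $r$ have total size at most $C^r\max_{[0,1]}|P|$. Hence, for $r=\lfloor c'\log d\rfloor$ with a small absolute constant $c'$,
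$$\Big|\int P\,d\nu\Big|\le d^{-c/2}\max_{[0,1]}|P|\qquad\text{whenever }\deg P\le r+1.\tag{10}$$

By Kantorovich duality, $\frac1d\|x-x'\|_1=\frac1d\sum_i(f(x_i)-f(x_i'))$ for some 1-Lipschitz $f$. We may take $f$ constant beyond $2Lw$. Write $f=f_1+f_2$, where $f_1(x)=f(\min\{x,w'\})$, and regard both parts as functions of $u\in[0,1]$.

* The function $f_1$ is $4w'$-Lipschitz. Apply (Q5) and use $u\le x/w'$. The approximation error, averaged over either spectrum, is at most $C(\sqrt{w'}/r+w'/r^2)=O(\varepsilon)$.
* The function $f_2$ vanishes for $u\le1/2$, and $f_2/u$ is $Cw'L^2$-Lipschitz. Approximate $f_2/u$ by (Q5) and multiply by $u$. The average error is at most $CL^2/r=o(\varepsilon)$.

Both polynomials can be taken bounded by polylog, after subtracting $f(0)$. So (10) gives $\frac1d\|x-x'\|_1=O(\varepsilon)$. This proves Theorem 1(b). ∎
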